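\documentclass[11pt]{article}

\usepackage{fullpage,amsthm,amsmath,amssymb,url,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\toll}{\mathsf{toll}}
\newcommand{\rim}{\mathsf{rim}}
\newcommand{\exits}{\mathsf{exits}}
\newcommand{\en}{\mathcal{E}}

\begin{document}

\title{An Approximation Scheme for Capacitated\\ Location Problems on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give a randomized polynomial-time approximation scheme for \textsc{Capacitated $k$-Median} and \textsc{Capacitated Facility Location} on edge-weighted graphs that exclude a fixed minor. Capacities are hard and may differ between facilities, opening costs are arbitrary, and no constraint is violated. Cohen-Addad, Le, Pilipczuk, and Pilipczuk (FOCS 2023) obtained quasi-polynomial-time schemes for these problems and left open whether polynomial time is possible. Our scheme runs in expected time $n^{O_h(1/\eps)}$ on $K_h$-minor-free graphs. It applies to every problem in which each vertex chooses a polynomially bounded integer supply, at an arbitrary price and under a global budget, and the chosen supplies must then be transported. The main ingredient is a separator theorem for minor-free graphs. It provides random balanced separators across which any transport can be summarized in $O(\eps^{-1}\log n)$ bits, at an expected relative loss of $O(\eps/\log n)$. The proof does not use the graph minor structure theorem.
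\end{abstract}

\section{Introduction}

Many approximation schemes for location problems cut the input along separators and record how a solution crosses them. When facilities have capacities, the record must say how many clients cross at each place. This typically leads to tables of quasi-polynomial size. In this paper we show that, on graphs excluding a fixed minor, the separators can be chosen so that tables of polynomial size suffice. The outcome is a single approximation scheme for a family of location problems with load constraints.

\subsection{General context}

\paragraph{Capacitated location problems.}
We are given clients and candidate facilities in a metric space, and each facility has a capacity. We must open some facilities, each at most once, and assign every client to an open facility without exceeding the capacities. In \textsc{Capacitated $k$-Median} at most $k$ facilities may be opened, and we minimize the sum of the distances from the clients to their facilities. In \textsc{Capacitated Facility Location} their number is free, but we also pay an opening cost for each of them.

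In general metrics, the second problem has constant-factor approximation algorithms~\cite{PTW,BGG}. So do its variants with a uniform lower bound on the loads~\cite{Svitkina} and with opening costs that are non-decreasing functions of the load, known as \textsc{Universal Facility Location}~\cite{MP}. For \textsc{Capacitated $k$-Median}, embeddings into trees give the ratio $O(\log k)$, see~\cite{ABMMW}. Constant ratios are known if either the capacities or the number of facilities may be exceeded by a factor $1+\eps$~\cite{DemirciLi,DaiLi}.

\paragraph{Approximation schemes in structured metrics.}
Without capacities, polynomial-time approximation schemes are known for $k$-median in the Euclidean plane~\cite{ARR} and on minor-free graphs~\cite{CKM}, and for facility location on planar graphs~\cite{CPP}. For $k$-median with uniform capacities, Cohen-Addad~\cite{CA} gave a quasi-polynomial-time scheme in doubling metrics. The same paper presents a polynomial-time scheme in the Euclidean plane, based on rounding the numbers of clients that pass through the portals of a dissection. Rounded portal flows also appear in the recent schemes for Euclidean vehicle routing~\cite{Sitters,FGMRS}.

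\paragraph{Embeddings into graphs of small treewidth.}
Cohen-Addad, Le, Pilipczuk, and Pilipczuk~\cite{CLPP} used random balanced cuts to embed minor-free metrics of polynomial aspect ratio into graphs of polylogarithmic treewidth, with expected distortion $1+\eps$. They deduced quasi-polynomial-time schemes for both capacitated problems on minor-free graphs, and left the improvement to polynomial time open. For planar graphs, the treewidth bound was reduced to $O(\eps^{-1}\log^3n)$ by Chang et al.~\cite{CCCLPP} and recently to $O(\eps^{-1}\log n)$ by Le~\cite{Le}.

Better embeddings do not by themselves give polynomial time. The dynamic program for capacitated problems stores one flow value for each vertex of a bag, so it takes $n^{O(w)}$ steps on treewidth $w$. Moreover, $w=\Omega(\log n)$ is necessary for constant distortion, already for planar graphs~\cite{CG}.

\subsection{Our results}

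\paragraph{Transport cost.}
Let $G$ be a connected graph with non-negative edge lengths, and let $b\in\Z^{V(G)}$ have sum zero. We view $b$ as a collection of positive and negative units placed on the vertices. Its \emph{transport cost} $\|b\|_G$ is the minimum total distance of a pairing of the positive units with the negative ones. This is the value of an uncapacitated minimum-cost flow problem. Hence it is computable in polynomial time and satisfies $\|b+b'\|_G\le\|b\|_G+\|b'\|_G$.

\paragraph{A general problem.}
All our applications are special cases of the following problem.

\begin{center}
\fbox{\begin{minipage}{14cm}
\textsc{Supply Selection}\\
{\sl Input}: a connected graph $G$ with edge lengths in $\N$, a \emph{budget} $k\in\N$, and, for each vertex, a list of \emph{options} $(b,f,\kappa)\in\Z\times\N\times\N$.\\
{\sl Solution}: one option $(b_v,f_v,\kappa_v)$ for each vertex $v$, with $\sum_v b_v=0$ and $\sum_v\kappa_v\le k$.\\
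{\sl Minimize}: $\sum_v f_v+\|b\|_G$.
\end{minipage}}
\end{center}

We call $b$ the \emph{supply} and $f$ the \emph{price} of an option. Supplies and the budget are written in unary, while lengths and prices are written in binary. We denote by $n$ the size of the input and by $\opt$ the optimal cost. The lists need not satisfy any monotonicity or convexity condition.

\begin{theorem}\label{thm:main}
For every $h$ there is a randomized algorithm that, given $\eps\in(0,1]$ and a feasible instance of \textsc{Supply Selection} on a $K_h$-minor-free graph, returns a solution in expected time $n^{O_h(1/\eps)}$. With probability at least $1/2$, this solution costs at most $(1+\eps)\opt$.
\end{theorem}

\begin{corollary}\label{cor:main}
On every proper minor-closed class of graphs, \textsc{Capacitated $k$-Median} and \textsc{Capacitated Facility Location} have randomized polynomial-time approximation schemes that violate no constraint. This remains true if each facility has an arbitrary set of permitted loads and an arbitrary non-negative cost for each of them.
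\end{corollary}

\begin{proof}
Attach each client and each facility to its location as a new pendant vertex, by an edge of length zero. For $h\ge4$ this creates no $K_h$-minor. Give the old vertices the single option $(0,0,0)$ and the clients the single option $(1,0,0)$. A facility gets the option $(0,0,0)$ and, for each permitted load $x$ not exceeding the number of clients, the option $(-x,f(x),1)$, where $f(x)$ is the cost of that load. If the number of open facilities is free, let $k$ be the number of facilities. Now apply Theorem~\ref{thm:main}.
\end{proof}

In particular, Corollary~\ref{cor:main} covers non-uniform lower bounds and \textsc{Universal Facility Location}. The success probability can be amplified by repetition. For \textsc{Capacitated $k$-Median} on minor-free graphs, we know of no published polynomial-time algorithm that respects all constraints and achieves even a constant ratio.

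\subsection{Outline of the algorithm}

Let $\tau$ be of order $\eps^{-1}\log n$. We split the instance recursively along balanced separators. A path that crosses a separator is diverted through one of $O(\tau)$ \emph{portals}, and the detour is proportional to the \emph{radius} of that portal. Recording the exact flow through all portals would take $\Theta(\tau\log n)$ bits.

We therefore require the portals to form a tree in which adjacent portals have comparable radii and lie at a distance comparable to these radii. The flow through a portal of radius $r$ is rounded to a multiple of roughly $\lambda/r$, for a suitable $\lambda$, and the remainder is sent to the parent. No unit of flow is lost, so the loads of the facilities are unchanged. The rounding costs no more than the detours, up to a constant factor, and its result is described by $O(\tau)$ bits (Section~\ref{sec:scheme}).

The main work is to find such separators (Section~\ref{sec:sep}). In the Euclidean plane one cuts along a line, so the portals are automatically close to each other. A separator of a minor-free graph may instead be scattered, and its parts may need very different radii. We build a random hierarchy of connected clusters and look for a separator that meets few clusters \emph{on all levels together}. We find it by linear programming duality. In the dual multicommodity flow, a cluster may be traversed in one step. A large flow forces many pairs of routes to intersect, as in the separator theorems of~\cite{BLR,Matousek,Lee}. On the other hand, our hierarchy allows few intersections, because a cluster typically reaches the boundary of only a constant number of its ancestors.

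\section{Preliminaries}

We fix $h\ge4$. From now on, all constants, including those in the $O$-notation, may depend on $h$ and on nothing else. Logarithms are binary unless a base is shown. Numbers given to algorithms are rational.

\subsection{Graphs and portal separators}

\paragraph{Graphs.}
Until the proof of Theorem~\ref{thm:main}, $G$ is a connected $K_h$-minor-free graph with vertex set $V$, where $|V|\ge2$, and all edges have length one. We write $d$ for its distance and $B(v,r)$ for the closed ball of radius $r$ around $v$. The \emph{diameter} of a vertex set is always measured by $d$. For $X\subseteq V$, we denote by $N[X]$ its closed neighborhood and by $\partial X$ the set of vertices of $X$ that have a neighbor outside $X$. A set is \emph{connected} if it induces a connected subgraph. Two sets \emph{touch} if they intersect or are joined by an edge.

A \emph{weighting} is a non-negative function $\omega$ on $V$ that is not identically zero, and $\omega(X)=\sum_{v\in X}\omega(v)$. The set $X$ is \emph{heavy} if $\omega(X)>\omega(V)/2$. A set $S$ is \emph{$\omega$-balanced} if no component of $G-S$ is heavy.

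\paragraph{Padded partitions.}
The following result goes back to Klein, Plotkin, and Rao~\cite{KPR}; for this form see~\cite{AGGNT}. The parts can be assumed connected, since splitting them into their components cuts no further ball.

\begin{proposition}\label{prop:padded}
There is a constant $\beta\ge1$ such that, for every $\Delta>0$, one can sample in polynomial time a partition of $V$ into connected parts of diameter at most $\Delta$ with the following property. For all $v\in V$ and $r\ge0$, the probability that $B(v,r)$ is not contained in one part is at most $\beta r/\Delta$.
\end{proposition}

We call this a \emph{padded partition of scale $\Delta$}. If $\Delta\ge|V|$ we take it to be $\{V\}$. We fix the constant $K=\lceil40\beta\rceil$.

\paragraph{Portal separators.}
A \emph{portal separator} consists of a set $S\subseteq V$, a rooted tree $J$ whose nodes are called \emph{portals}, and a map $a:S\to J$. Each portal $j$ has a \emph{position} $p_j\in V$ and an integer \emph{radius} $r_j$ with $K\le r_j\le K|V|$. We require that
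\begin{enumerate}
\item if $i$ is the parent of $j$, then $r_i=Kr_j$ and $d(p_i,p_j)\le4r_i$, and
\item $d(v,p_{a(v)})\le5r_{a(v)}$ for every $v\in S$.
\end{enumerate}
It is \emph{$\omega$-balanced} if $S$ is. We set $\toll(v)=r_{a(v)}-K$ for $v\in S$, and $\toll(v)=0$ for $v\notin S$.

\subsection{Regions and hierarchies}

\paragraph{Regions.}
A \emph{region system} is a finite family of connected sets, called \emph{regions}, whose union is $V$. The same set may occur several times. Each region $R$ has a \emph{capacity} $\cp(R)\ge0$. For $S\subseteq V$, we write $\cp[S]$ for the total capacity of the regions that intersect $S$.

A \emph{chain} from $u$ to $v$ is a non-empty sequence of distinct regions such that the first contains $u$, the last contains $v$, and consecutive ones touch. Given lengths $\ell(R)\ge0$, we denote by $\ell(\Gamma)$ the total length of a chain $\Gamma$, and by $\dist_\ell(u,v)$ the minimum length of a chain from $u$ to $v$. This function is symmetric and satisfies the triangle inequality, although $\dist_\ell(v,v)$ may be positive.

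\paragraph{Hierarchies.}
A \emph{hierarchy} is a region system whose regions are the nodes of a rooted tree, such that the root is $V$, every inner node is partitioned by its children, and every inner node has capacity at most one. Its \emph{depth} is the largest number of inner nodes on a path from the root to a leaf. Every node counts as its own ancestor and descendant. For a node $X$, let $\exits(X)$ be the number of inner nodes $D$ that are ancestors of $X$ and satisfy $X\cap\partial D\ne\emptyset$. The \emph{energy} of the hierarchy is
\[
\en=\sum_{X\text{ leaf}}\cp(X)^2+\sum_{X}\cp(X)\,\exits(X).
\]

\section{Constructing portal separators}\label{sec:sep}

In this section we construct random balanced portal separators with few portals and small expected tolls (Theorem~\ref{thm:sep}). We first show that a hierarchy of small energy has a cheap balanced separator (Lemma~\ref{lem:hier}), and then we construct a suitable hierarchy (Lemma~\ref{lem:one}).

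Our first lemma turns lengths on regions into a separator. It adapts the argument of~\cite{KPR} to regions. Statements of this kind are used for separators in region intersection graphs, see~\cite{Lee} and also~\cite{DRSW}. We prove the version that we need.

\begin{lemma}\label{lem:round}
Given a region system with lengths $\ell$, a weighting $\omega$, and $\delta>0$, one can find in polynomial time a set $S$ with
\[
\cp[S]\le\frac{3h+1}{\delta}\sum_R\cp(R)\ell(R)
\]
such that $\dist_\ell(u,v)\le9h10^h\delta$ whenever $u$ and $v$ lie in a heavy component of $G-S$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_R\cp(R)\ell(R)$ and $\delta_i=10^i\delta$. Call a region \emph{short} if its length is at most $\delta$. The other regions have total capacity at most $\Sigma/\delta$. Initially, $S$ consists of the vertices that lie in no short region, and $G_0$ is the heavy component of $G-S$. We then perform rounds $i=1,\dots,h$. Whenever a required heavy component does not exist, we stop.

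In round $i$, the \emph{fragments} are the components of $G[R\cap V(G_{i-1})]$ for the short regions $R$. Each inherits the length of its region. Pick a vertex $x_i$ of $G_{i-1}$. For $v\in V(G_{i-1})$, let $g_i(v)$ be the minimum length of a chain of fragments from $x_i$ to $v$. The set $B_i(t)=\{v:g_i(v)\le t\}$ is connected or empty. Let $S_i(t)$ be the set of its neighbors in $G_{i-1}-B_i(t)$, and let $m_i$ be the least $t$ for which $B_i(t)$ is heavy.

If a short region $R\subseteq V(G_{i-1})$ intersects $S_i(t)$, then $t<\max_Rg_i\le t+\ell(R)$. By averaging, every interval of length $\delta$ contains a value $t$ for which these regions have total capacity at most $\Sigma/\delta$. We choose such values
\[
t_i\in[m_i-\delta_i-\delta,\ m_i-\delta_i],\qquad t_i^-\in[m_i-2\delta,\ m_i-\delta],\qquad t_i^+\in[m_i,\ m_i+\delta].
\]
This takes polynomial time, as there are at most $|V|+1$ different sets $B_i(t)$. We add $S_i(t_i)$, $S_i(t_i^-)$, and $S_i(t_i^+)$ to $S$. We set $B_i=B_i(t_i)$ and let $G_i$ be the heavy component of $G_{i-1}-B_i$.

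A short region that is still disjoint from $S$ after round $i$ is either contained in $G_i$ or disjoint from it. Thus each short region is accounted for in the first round in which it intersects $S$. This gives the bound on $\cp[S]$.

Suppose that, at the end, $G-S$ has a heavy component $W$. If $W\subseteq V(G_{i-1})$, then each of $B_i(t_i^-)$ and $B_i(t_i^+)$ either contains $W$ or is disjoint from it. The first set is not heavy and the second is heavy. Therefore
\begin{equation}\label{eq:annulus}
m_i-2\delta<g_i(v)\le m_i+\delta\qquad\text{for all }v\in W,
\end{equation}
and $W\subseteq V(G_i)$. By induction, all $h$ rounds are performed and \eqref{eq:annulus} holds for all of them. If $m_i\le\delta_i+2\delta$ for some $i$, then any two vertices of $W$ satisfy $\dist_\ell\le2(\delta_i+3\delta)$ and we are done. So assume otherwise. Then $t_i\ge\delta$ for every $i$, and $B_1,\dots,B_h$ are non-empty, connected, and pairwise disjoint.

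\begin{claim}\label{cl:tail}
For every $v\in W$ there is a connected set $T(v)\ni v$ that is disjoint from $B_1,\dots,B_h$, has a neighbor in each of them, and satisfies $\dist_\ell(u,v)\le2\delta_h$ for all $u\in T(v)$.
\end{claim}

\noindent\emph{Proof of claim.}
Fix $i$ and a shortest chain $Y_1,\dots,Y_p$ of fragments of round $i$ from $x_i$ to $v$. Let $Y_s$ be the last member that touches $B_i$. Every prefix of length at most $t_i$ lies inside $B_i$, and the member following it touches $B_i$. As $g_i(v)>t_i$, the prefix ending with $Y_s$ has length more than $t_i$. Hence $Y_s,\dots,Y_p$ has length at most $g_i(v)-t_i+\delta\le\delta_i+3\delta$.

Let $y=v$ if $s=p$, and otherwise let $y\in Y_s\cap N[Y_{s+1}]$. In both cases $y\notin B_i$. Let $Y_s'$ be the component of $G[Y_s\setminus B_i]$ containing $y$. It has a neighbor in $B_i$. The set $T_i=Y_s'\cup Y_{s+1}\cup\dots\cup Y_p$ is connected, contains $v$, and avoids $B_i$. Thus it lies in $G_i$.

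Suppose that $j>i$ and $T_i$ lies in $G_{j-1}$. Each of the sets forming $T_i$ is then contained in a fragment of round $j$ of the same length. By \eqref{eq:annulus}, every $u\in T_i$ satisfies
\[
g_j(u)\ge g_j(v)-\delta_i-3\delta>m_j-\delta_i-5\delta\ge m_j-\delta_j\ge t_j .
\]
So $T_i$ avoids $B_j$ and lies in $G_j$. By induction it lies in $G_h$, and we take $T(v)=T_1\cup\dots\cup T_h$.\hfill$\diamond$
\medskip

Choose a maximal subset of $W$ whose distinct vertices are pairwise at $\dist_\ell$ more than $4\delta_h$. The sets that Claim~\ref{cl:tail} gives for these vertices are pairwise disjoint. There are fewer than $h$ of them, since otherwise they form, with $B_1,\dots,B_h$, a $K_{h,h}$-minor and hence a $K_h$-minor. Every vertex of $W$ is within $4\delta_h$ of a chosen vertex. Moreover, $W$ is connected and adjacent vertices of $W$ are within $2\delta$ of each other. Hence any two vertices of $W$ are within $h(8\delta_h+2\delta)\le9h\delta_h$.
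\end{proof}

The next lemma is a form of the crossing argument of Biswal, Lee, and Rao~\cite{BLR}.

\begin{lemma}\label{lem:cross}
There is a constant $\gamma>0$ with the following property. Consider an experiment that draws two vertices independently from a distribution $\omega$ and then, possibly using further randomness, either fails or outputs a connected set containing both. If it succeeds with probability at least $1/8$, then two independent runs output intersecting sets with probability at least $\gamma$.
\end{lemma}

\begin{proof}
Let $\pi(u,v)$ be the success probability given the drawn vertices. Draw independently from $\omega$ a vertex $u_i$ for each vertex $i$ of $K_h$, and a vertex $v_e$ for each edge $e$ of $K_h$. For each incident pair $(i,e)$, run the rest of the experiment on $(u_i,v_e)$ with fresh randomness. By two applications of Jensen's inequality, all runs succeed with probability
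\[
\E\prod_{i\in e}\pi(u_i,v_e)\ \ge\ \E\prod_{i}\prod_{e}\pi(u_i,v_e)\ \ge\ (\E\,\pi)^{h\binom h2}\ \ge\ 8^{-h^3}.
\]
Suppose that this happens, and let $P_{i,e}$ be a path from $u_i$ to $v_e$ inside the corresponding output. We show that $P_{i,e}$ intersects $P_{i',e'}$ for some $i\ne i'$ and $e\ne e'$.

Assume not, and let $e=\{i,j\}$ with $i<j$. The vertex $u_j$ is not on $P_{i,e}$, because it lies on $P_{j,e'}$ for another edge $e'$. Truncate $P_{j,e}$ just before its first vertex on $P_{i,e}$. After doing this for all $e$, take for each $i$ the union of its paths. These $h$ sets are connected, pairwise disjoint, and pairwise adjacent. They form a $K_h$-minor, a contradiction.

Two runs with $i\ne i'$ and $e\ne e'$ are independent runs of the whole experiment, and there are at most $h^4$ such pairs. So we can take $\gamma=8^{-h^3}/h^4$.
\end{proof}

\begin{lemma}\label{lem:hier}
Given a weighting $\omega$ and a hierarchy of depth at most $L$ and energy $\en$, where $L\ge1$, one can find in polynomial time an $\omega$-balanced set $S$ with $\cp[S]=O(\sqrt{\en}+L)$.
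\end{lemma}

\begin{proof}
Normalize $\omega(V)=1$, and choose a positive integer $\Lambda=O(\sqrt\en+L)$ with $\gamma\Lambda^2>2\en+2L\Lambda$. Consider the linear program
\[
\text{minimize}\quad\sum_X\cp(X)\ell(X)+\Lambda\sum_{(u,v)\in V^2}\omega(u)\omega(v)z(u,v)
\]
over $\ell,z\ge0$, subject to $\ell(\Gamma)+z(u,v)\ge1$ for every pair $(u,v)$ and every chain $\Gamma$ from $u$ to $v$. It is solvable in polynomial time, because violated constraints can be found by shortest-path computations.

The dual program assigns a flow $\phi(\Gamma)\ge0$ to each chain with specified ends, and maximizes the total flow. At most $\cp(X)$ flow may use a node $X$, and at most $\Lambda\omega(u)\omega(v)$ flow may go from $u$ to $v$.

\begin{claim}\label{cl:flow}
The optimal value is less than $\Lambda/8$.
\end{claim}

\noindent\emph{Proof of claim.}
Suppose that $\phi$ is a feasible flow of value at least $\Lambda/8$. Let $\Xi$ be the sum of $\phi(\Gamma)\phi(\Gamma')$ over the ordered pairs of chains whose unions intersect. Draw $u$ and $v$ from $\omega$, and output the union of each chain $\Gamma$ from $u$ to $v$ with probability $\phi(\Gamma)/(\Lambda\omega(u)\omega(v))$. Lemma~\ref{lem:cross}, applied to this experiment, gives $\Xi\ge\gamma\Lambda^2$.

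For an upper bound, consider an intersecting pair. Among the nodes of either chain that intersect the union of the other chain, choose a node $D$ closest to the root. Say that $D$ belongs to $\Gamma$. Then $\Gamma'$ contains a descendant of $D$ but no proper ancestor of $D$. If $D$ is a leaf, both chains use $D$. If $D$ is an inner node, then either $\Gamma'$ starts at a vertex of $D$, or it steps from a node disjoint from $D$ to a descendant $X$ of $D$. In the second case $X$ intersects $\partial D$. Consequently,
\[
\Xi\le\sum_{X\text{ leaf}}\cp(X)^2+2\sum_{D\text{ inner}}\cp(D)\Bigl(\Lambda\omega(D)+\sum_{\substack{X\text{ descendant of }D\\X\cap\partial D\neq\emptyset}}\cp(X)\Bigr).
\]
Inner nodes have capacity at most one, and each vertex lies in at most $L$ of them. Thus $\Xi\le2\en+2L\Lambda$, contrary to the choice of $\Lambda$.\hfill$\diamond$
\medskip

Take an optimal solution $(\ell,z)$ and apply Lemma~\ref{lem:round} with $\delta=1/(18h10^h)$. By Claim~\ref{cl:flow}, the resulting set satisfies $\cp[S]=O(\Lambda)$. If $G-S$ had a heavy component $W$, then $\dist_\ell\le1/2$, and hence $z\ge1/2$, on $W\times W$. The objective value would be at least $\Lambda\omega(W)^2/2>\Lambda/8$. So $S$ is balanced.
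\end{proof}

We now construct the hierarchy. Its clusters grow around a small set of centers that come close to every ball of substantial weight; hitting sets for balls are also used for the cuts in~\cite{Le}. The growing step follows the connected zero-extensions of Englert et al.~\cite{EGKRTT}. We alternate it with a step that merges clusters.

\begin{lemma}\label{lem:one}
Given weightings $\omega$ and $\mu$ and an integer $\tau\ge\max\{2,\log|V|\}$, one can find an $\omega$-balanced portal separator with $O(\tau)$ portals and
\[
\sum_{v\in V}\mu(v)\toll(v)=O(\mu(V)/\tau).
\]
The expected running time is polynomial in the input size and $\tau$.
\end{lemma}

\begin{proof}
Normalize $\omega(V)=\mu(V)=1$. Let $\nu=\omega+\mu$ and $\theta=1/\tau^2\le1/4$.

\medskip\noindent\emph{Centers.}
For each vertex $v$, let $\rho(v)$ be the least integer with $\nu(B(v,\rho(v)))>\theta$. Scan the vertices in non-decreasing order of $\rho$. Declare $v$ a \emph{center} if $B(v,\rho(v))$ is disjoint from the corresponding balls of all earlier centers. There are at most $2\tau^2$ centers. Let $\sigma(v)$ be the distance from $v$ to the nearest one. Then $\sigma(v)\le2\rho(v)$, so
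\begin{equation}\label{eq:light}
\nu(B(v,r))\le\theta\qquad\text{whenever }r<\sigma(v)/2.
\end{equation}

\noindent\emph{Atoms.}
For each $i\ge0$ choose an integer $t_i\in[2^i,2^{i+1})$ uniformly at random. Split the set $\{v:t_i\le\sigma(v)<t_{i+1}\}$ according to an independent padded partition of scale $2^{i-3}$. The resulting sets, and the singletons of the centers, are the \emph{atoms}. The atom containing $v$ has diameter at most $\sigma(v)/8$.

If $\sigma(v)\ge2$, then some $t_i$ lies in $\{\sigma(v),\sigma(v)+1\}$ with probability $O(1/\sigma(v))$. Also, the padded partition applied to $v$ has scale at least $\sigma(v)/32$. Hence, for every $v$,
\begin{equation}\label{eq:atom}
\Pr\bigl[N[v]\text{ is not contained in one atom}\bigr]=O\bigl(1/(\sigma(v)+1)\bigr).
\end{equation}

\noindent\emph{Clusters.}
For $j\ge1$ let $\Pi_j$ be a padded partition of scale $K^j$. These partitions are independent of each other and of the atoms. We define families $\mathcal D_j$ of pairwise disjoint connected sets, the \emph{clusters of level $j$}. Each cluster has a designated center that it contains. We write $A_j$ for the union of $\mathcal D_j$. The family $\mathcal D_0$ consists of the singletons of the centers. Round $j\ge1$ has two steps.
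\begin{enumerate}
\item For each $Q\in\Pi_j$ that contains a center, call the components of $G[Q\setminus A_{j-1}]$ \emph{pieces of level $j$}. As $Q$ is connected, each piece has a neighbor in $Q\cap A_{j-1}$. Add the piece to the cluster of one such neighbor.
\item Group the enlarged clusters according to the part of $\Pi_j$ that contains their designated center. For each group, put the components of the subgraph induced by its union into $\mathcal D_j$.
\end{enumerate}
By induction, clusters of level $j$ have diameter at most $K^j+2(4K^{j-1}+K^j)\le4K^j$. Let $L\le\tau$ be the least integer with $K^L\ge|V|$. Then $\mathcal D_j=\{V\}$ for all $j\ge L$.

The inner nodes of our hierarchy are the clusters of levels $1,\dots,L$. The leaves of level $0$ are the members of $\mathcal D_0$. The leaves of level $j\ge1$ are the components of the intersections of the pieces of level $j$ with the atoms. The children of a cluster of level $j\ge1$ are the clusters of level $j-1$ and the leaves of level $j$ that it contains.

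\medskip\noindent\emph{Rims and capacities.}
We give each node $X$ a vertex set $\rim(X)$ and a capacity.
\begin{itemize}
\item If $X$ is a leaf of level $0$, then $\rim(X)=X$ and $\cp(X)=0$.
\item If $X$ is a leaf of level $j\ge1$, fix $v\in X$, so that $X\subseteq B(v,\sigma(v)/8)$. If $\sigma(v)<16$, let $\rim(X)=\partial X$. Otherwise, let $\rim(X)$ be a set of least $\nu$-weight among $\partial X$ and the spheres $\{u:d(u,v)=r\}$ with integer $r\in[\sigma(v)/8,\sigma(v)/4]$. Set $\cp(X)=K^j\nu(\rim(X))/\theta$.
\item If $X$ is a cluster of level $j\ge1$, then $\rim(X)=\partial X$. We call $X$ \emph{full} if $\omega(X)>1/2$ or $K^j\nu(\partial X)\ge\theta$. Set $\cp(X)=1$ if $X$ is full, and $\cp(X)=K^j\nu(\partial X)/\theta$ otherwise.
\end{itemize}
Leaves are never full. In the second case, when $\sigma(v)\ge16$ there are at least $\sigma(v)/16$ spheres to choose from. So \eqref{eq:light} gives $\nu(\rim(X))\le16\theta/\sigma(v)$, whatever the value of $\sigma(v)$. As $\sigma(u)\le9\sigma(v)/8$ for $u\in X$, a leaf $X$ of level $j\ge1$ satisfies
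\begin{equation}\label{eq:leaf}
\cp(X)\le K^j\nu(\partial X)/\theta\qquad\text{and}\qquad\cp(X)\le18K^j/\sigma(u)\quad\text{for all }u\in X.
\end{equation}
Moreover,
\begin{equation}\label{eq:enclose}
\text{if $X$ is not full, then no $\omega$-heavy component of $G-\rim(X)$ intersects $X$.}
\end{equation}
Indeed, a component that intersects $X$ lies inside $X$ or inside the ball bounded by the chosen sphere. For leaves of level $0$ there is no such component, and in the other cases these sets have $\omega$-weight at most $1/2$.

We bound the energy in three steps. Let $s(v)=K^{j(v)}$ be the largest power of $K$ not exceeding $\max\{1,\sigma(v)\}$. Let $R(v)=K^i$, where $i\ge1$ is the first index for which $B(v,\sigma(v)+1)$ lies in one part of $\Pi_i$. That part contains a center, so $N[v]\subseteq A_i$ and $R(v)\ge s(v)$. Call $v$ \emph{exposed} if $N[v]$ is not contained in one atom, or if it is not contained in one part of $\Pi_i$ for some $i\ge\max\{1,j(v)\}$. Let $\chi(v)$ be the indicator of this event.

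\begin{claim}\label{cl:exposed}
If $v\in\partial X$ for some node $X$, then $v$ is exposed. For every vertex $v$, we have $\E[R(v)^2\chi(v)]=O(s(v))$ and $\E[R(v)\chi(v)]=O(1)$.
\end{claim}

\noindent\emph{Proof of claim.}
Suppose that $v$ is not exposed. Then $N[v]$ lies in one atom, so it contains no center. Let $i\ge1$ be the first index for which $A_i$ intersects $N[v]$. Some part of $\Pi_i$ contains a center and a vertex of $N[v]$, so $K^i\ge\sigma(v)-1$. This implies $i\ge j(v)$. Hence $N[v]$ lies in that part, in one piece, and in one leaf. Therefore $v$ is on the boundary of no node.

The partitions $\Pi_i$ split $B(v,\sigma(v)+1)$ independently, with probabilities at most $\beta K^{j(v)+1-i}$. The event $R(v)>K^ms(v)$ requires a split in each of the rounds $j(v)+1,\dots,j(v)+m$. Even if we condition on the atoms or on one of the partitions $\Pi_i$, its probability is thus at most $\beta^mK^{-(m-1)(m-2)/2}$ for $m\ge1$. Under each such conditioning, the expectation of $R(v)^2$ is therefore $O(s(v)^2)$.

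By \eqref{eq:atom} and Proposition~\ref{prop:padded}, the probabilities of the events that expose $v$ sum to $O(1/s(v))$. A union bound over these events gives the first estimate. The second follows from $R(v)\le R(v)^2/s(v)$.\hfill$\diamond$

\begin{claim}\label{cl:absorb}
Condition on the atoms and on the first $j$ rounds, and let $X$ be a node of level $j$. For $m\ge1$, the set $N[X]$ lies in one cluster of level $j+2m$ with probability at least $1-2^{-m}$. In particular, the conditional expectation of $\exits(X)$ is at most $4$.
\end{claim}

\noindent\emph{Proof of claim.}
Fix $v\in X$. The ball $B(v,4K^j+1)$ contains $N[X]$ and a center. Call a round $i>j$ \emph{good} if $B(v,10K^{i-1})$ lies in one part of $\Pi_i$. The rounds are good independently, each with probability at least $1-10\beta/K\ge3/4$.

Suppose that rounds $i$ and $i+1$ are good. Round $i$ ensures that $N[X]\subseteq A_i$. The clusters of level $i$ that intersect $N[X]$ have their designated centers in $B(v,10K^i)$, so round $i+1$ puts them in the same group. As $N[X]$ is connected, it lies in one cluster of level $i+1$.

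Each of the disjoint pairs of rounds $(j+1,j+2),(j+3,j+4),\dots$ is good with probability more than $1/2$, which proves the first assertion. If $N[X]$ lies in one cluster of level $j+2m$, then $\exits(X)\le2m$. The second assertion follows.\hfill$\diamond$

\begin{claim}\label{cl:energy}
The expected energy of the hierarchy is $O(\tau^2)$.
\end{claim}

\noindent\emph{Proof of claim.}
If $u$ belongs to a leaf of level $j\ge1$, then $K^j\le R(u)$ and $\sigma(u)\ge s(u)$. By \eqref{eq:leaf} and the first part of Claim~\ref{cl:exposed},
\[
\sum_{X\text{ leaf}}\cp(X)\le\frac1\theta\sum_u\nu(u)R(u)\chi(u),\qquad
\sum_{X\text{ leaf}}\cp(X)^2\le\frac{18}\theta\sum_u\nu(u)\frac{R(u)^2\chi(u)}{s(u)}.
\]
Both sums have expectation $O(1/\theta)=O(\tau^2)$.

Next consider the inner nodes. At most $L$ of them are $\omega$-heavy. Call a cluster \emph{crowded} if it is adjacent to another cluster of the same level, and let $n_j$ be the number of crowded clusters of level $j$. By Claim~\ref{cl:absorb}, each of them is merged with another one within two rounds with probability at least $1/2$. Hence $\E[|\mathcal D_j|-|\mathcal D_{j+2}|]\ge\E[n_j]/4$. Summing over $j$ gives $\sum_j\E[n_j]\le8|\mathcal D_0|\le16\tau^2$.

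Let $D$ be a cluster of level $j\ge1$ that is neither heavy nor crowded. Then $\cp(D)\le K^j\nu(\partial D)/\theta$. Every $u\in\partial D$ is exposed and has a neighbor outside $A_j$, so $K^j<R(u)$. The powers of $K$ below $R(u)$ sum to at most $R(u)$. Thus all these clusters together have capacity at most $\theta^{-1}\sum_u\nu(u)R(u)\chi(u)$.

Altogether, $\E\sum_X\cp(X)=O(\tau^2)$. The nodes of level $j$ and their capacities are determined by the atoms and the first $j$ rounds. So Claim~\ref{cl:absorb} gives $\E\sum_X\cp(X)\exits(X)\le4\,\E\sum_X\cp(X)$, and the claim follows.\hfill$\diamond$

\medskip\noindent\emph{The separator.}
Repeat the construction until the energy is at most twice the bound of Claim~\ref{cl:energy}. The expected number of attempts is at most two. Lemma~\ref{lem:hier} then gives an $\omega$-balanced set $S_0$ with $\cp[S_0]=O(\tau)$.

For each $v\in S_0$, walk down from the root through the nodes containing $v$, and stop at the first node that is not full. Let $\mathcal X$ be the set of nodes where these walks stop, and let $J$ be the tree of full clusters that they visit. The root is full, so every member of $\mathcal X$ has its parent in $J$. All these nodes intersect $S_0$, and therefore
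\begin{equation}\label{eq:budget}
|J|+\sum_{X\in\mathcal X}\cp(X)\le\cp[S_0]=O(\tau).
\end{equation}
Let $S=\bigcup_{X\in\mathcal X}\rim(X)$. A component of $G-S$ that intersects $S_0$ is not heavy, by \eqref{eq:enclose}. Every other component lies in a component of $G-S_0$. Hence $S$ is $\omega$-balanced.

A cluster of level $j$ in $J$ becomes a portal of radius $K^j$, positioned at its designated center. For $v\in S$, choose $X\in\mathcal X$ with $v\in\rim(X)$, and let $a(v)$ be the parent of $X$. Clusters of level $j$ have diameter at most $4K^j$. A vertex in a leaf of level $j$ has $\sigma\le K^j$, so the rim of that leaf is within distance $K^j/4$ of it. These two facts give both conditions in the definition of a portal separator.

Finally, if $X$ has level $0$, then its parent has radius $K$ and the vertex assigned through $X$ has toll zero. If $X$ has level $j\ge1$, then its parent has radius at most $K^{j+1}$. The vertices assigned through $X$ then contribute at most $K^{j+1}\nu(\rim(X))=K\theta\,\cp(X)$ to $\sum_v\mu(v)\toll(v)$. By \eqref{eq:budget}, this sum is $O(\theta\tau)=O(1/\tau)$.
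\end{proof}

The algorithm does not know which vertices an optimal transport uses, so the tolls must be small at every vertex. We obtain this by the multiplicative weights method, see~\cite{AHK}.

\begin{theorem}\label{thm:sep}
There is a constant $c_0$ with the following property. Given a weighting $\omega$ and an integer $\tau\ge\max\{2,\log|V|\}$, one can sample an $\omega$-balanced portal separator with at most $c_0\tau$ portals such that $\E[\toll(v)]\le c_0/\tau$ for every $v\in V$. The expected running time is polynomial in the input size and $\tau$.
\end{theorem}

\begin{proof}
Write the bound of Lemma~\ref{lem:one} as $g\mu(V)$, where $g=\Theta(1/\tau)$. Let $R=K|V|$, which bounds every toll, and let $T=\lceil R\log|V|/g\rceil$. Start with $\mu_1\equiv1$. For $i=1,\dots,T$, apply Lemma~\ref{lem:one} to $\omega$ and $\mu_i$, denote the resulting tolls by $\toll_i$, and set $\mu_{i+1}(v)=\mu_i(v)(1+\toll_i(v)/R)$. Since $2^x\le1+x$ on $[0,1]$, every vertex $v$ satisfies
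\[
2^{\sum_i\toll_i(v)/R}\le\mu_{T+1}(V)\le|V|(1+g/R)^T\le|V|\,2^{2gT/R}.
\]
Hence $\frac1T\sum_i\toll_i(v)\le3g$. We return one of the $T$ separators uniformly at random.
\end{proof}

\section{The approximation scheme}\label{sec:scheme}

Fix an integer $M\ge1$, which will bound the number of units to be transported, and an integer
\begin{equation}\label{eq:tau}
\tau\ge1+\log(2KM|V|).
\end{equation}
A subproblem of our recursion is a finite set $I$ of \emph{items}, each located at a vertex of $G$. All subproblems live in the whole graph $G$; only the items are divided. We write $|z|$ for the sum of the absolute values of a vector $z$. A vector $z\in\Z^I$ is \emph{admissible} if its sum is zero and $|z|\le2M$. For a vector $z$ of sum zero, $\|z\|$ is the transport cost obtained by placing its values at the locations of the items.

Consider a portal separator given by Theorem~\ref{thm:sep}. We regard its portals as new items, located at their positions. Let $c_1=1+Kc_0$. A \emph{pattern} of the separator is a vector $y\in\Z^J$ with $|y|\le M$ for which there are a power of two $\lambda\in[1,2KM|V|]$ and integers $\alpha_j$ such that
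\[
y_j=\alpha_j\lceil\lambda/r_j\rceil\quad\text{for every non-root portal }j,\qquad\text{and}\qquad\sum_j|\alpha_j|\le c_1\tau .
\]
To count patterns, observe that for every $\xi>0$,
\begin{equation}\label{eq:count}
\bigl|\{\alpha\in\Z^p:|\alpha|\le c_1\tau\}\bigr|\le e^{\xi c_1\tau}\Bigl(\sum_{i\in\Z}e^{-\xi|i|}\Bigr)^p\le e^{\xi c_1\tau}(1+2/\xi)^p\le\exp(\xi c_1\tau+2p/\xi).
\end{equation}
By \eqref{eq:tau}, there are at most $\tau$ choices for $\lambda$ and at most $2M+1\le2^\tau$ choices for the value at the root. Taking $\xi=1$, we see that a separator has $2^{O(\tau)}$ patterns. They can be listed in time $2^{O(\tau)}$.

\begin{lemma}\label{lem:split}
There is a constant $c_2$ with the following property. Fix an admissible $z\in\Z^I$, and sample a portal separator by Theorem~\ref{thm:sep}, for any weighting. Let $(I_1,I_2)$ be a partition of $I$, possibly depending on the separator, such that every path from an item of $I_1$ to an item of $I_2$ intersects $S$. Then there is a pattern $y$ such that $z_1=(z|_{I_1},-y)$ and $z_2=(z|_{I_2},y)$ are admissible and
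\[
\E\bigl[\|z_1\|+\|z_2\|\bigr]\le(1+c_2/\tau)\|z\|+c_2M .
\]
\end{lemma}

\begin{proof}
Before sampling, fix an optimal pairing for $z$ and a shortest path for each pair. There are at most $M$ paths, and they have at most $\|z\|+M$ vertices in total. Call a pair \emph{crossing} if it has one unit in $I_1$ and the other in $I_2$. For each crossing pair, choose a vertex $v\in S$ on its path and assign the pair to the portal $a(v)$. Let $s$ be the sum, over the crossing pairs, of the radii of their portals. Each such radius equals $K+\toll(v)$, so
\begin{equation}\label{eq:s}
\E[s]\le KM+c_0(\|z\|+M)/\tau .
\end{equation}
Let $y_j^0$ be the number of pairs assigned to $j$ whose positive unit is in $I_1$, minus the number of those whose positive unit is in $I_2$. Diverting each crossing pair through its portal gives
\begin{equation}\label{eq:divert}
\|(z|_{I_1},-y^0)\|+\|(z|_{I_2},y^0)\|\le\|z\|+10s .
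\end{equation}

We now round $y^0$. Let $\lambda$ be the least power of two with $\lambda\ge\max\{1,s/\tau\}$. It lies in the required range, since $s\le KM|V|$. Process $J$ from the leaves to the root. At a portal $j$, let $x_j$ be $y_j^0$ plus the remainders received from its children. If $j$ is the root, set $y_j=x_j$. Otherwise, divide with rounding towards zero:
\[
x_j=\alpha_j\lceil\lambda/r_j\rceil+e_j,\qquad|e_j|\le\lceil\lambda/r_j\rceil-1<\lambda/r_j .
\]
Set $y_j=x_j-e_j$ and send the remainder $e_j$ to the parent.

This procedure preserves the sum of the vector. As $|x_j|=|y_j|+|e_j|$, it also ensures $|y|\le|y^0|$. So $|y|$ is at most the number of crossing pairs. Each crossing pair contributes just one unit to each of $z|_{I_1}$ and $z|_{I_2}$, and hence $z_1$ and $z_2$ are admissible. Furthermore,
\[
\sum_j|\alpha_j|\le\sum_j\frac{r_j|x_j|}\lambda\le\sum_j\frac{r_j|y^0_j|}\lambda+\sum_{j\text{ non-root}}\frac{Kr_j|e_j|}\lambda\le\frac s\lambda+K|J|\le c_1\tau,
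\]
so $y$ is a pattern.

If $\lambda=1$, all remainders vanish. Otherwise $\lambda\le2s/\tau$, and moving a remainder to the parent costs at most $4Kr_j|e_j|\le4K\lambda$. In both cases $\|y-y^0\|\le8Kc_0s$. By \eqref{eq:divert} and the triangle inequality, $\|z_1\|+\|z_2\|\le\|z\|+O(s)$. The lemma follows from \eqref{eq:s}.
\end{proof}

\paragraph{The decomposition.}
Suppose that we are given $m\ge2$ items, called \emph{terminals}. We build a complete binary tree of height $q=\lceil\log_{5/4}m\rceil$ and give each node $x$ a set $I_x$ of weighted items. The weight of an item grows as it moves down the tree. This prevents a node from inheriting many portals of a distant ancestor.

Let $A=6(c_0+1)$. We maintain that every item has weight at most $\tau$ and that every $I_x$ has total weight at most $A\tau$. The root holds the terminals, each with weight $\tau/m$.

At an inner node $x$, place the weights of the items at their locations, and sample a portal separator $(S_x,J_x)$ for this weighting by Theorem~\ref{thm:sep}, with fresh randomness. Group the items by the components of $G-S_x$, and let each item located in $S_x$ form its own group. Every group weighs at most $A\tau/2$. We divide the groups into two sets, each of weight at most $2A\tau/3$. If some group weighs at least $A\tau/3$, it forms the first set. Otherwise, we add groups to the first set until its weight reaches $A\tau/3$ or no group remains.

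Each child of $x$ receives one of the two sets, with every weight $w$ replaced by $\min\{\tau,5w/4\}$. It also receives a copy of $J_x$, in which the root portal has weight $\tau$ and the other portals have weight one. Its total weight is at most $\frac56A\tau+(c_0+1)\tau=A\tau$, as required. At the leaves all terminals have weight $\tau$, so each leaf holds at most $A$ terminals. Each terminal belongs to exactly one leaf.

\paragraph{Plans.}
A \emph{plan} chooses a pattern $y_x$ at every inner node $x$. It gives the values $-y_x$ to the copy of $J_x$ in the first child and the values $y_x$ to the copy in the second child. Items keep their values further down the tree. A \emph{state} of a node $x$ is a vector of values that some plan gives to the non-terminal items of $I_x$.

A plan and a vector $b$ of integer values on the terminals define a vector $z_x\in\Z^{I_x}$ at every node. The plan is \emph{valid for $b$} if $z_x$ has sum zero at every leaf. Its \emph{cost} is then $\sum_{x\text{ leaf}}\|z_x\|$.

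\begin{lemma}\label{lem:dec}
The decomposition has the following properties.
\begin{enumerate}
\item Every node has $2^{O(\tau)}$ states.
\item If a plan is valid for $b$, then $b$ has sum zero and the plan costs at least $\|b\|$.
\item For every fixed admissible $b$ there is always a valid plan, and the expected minimum cost of such a plan is at most $e^{c_2q/\tau}(\|b\|+c_22^qM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a node $x$. At most $A$ of its non-terminal items have weight $\tau$, and their values can be chosen in at most $(2M+1)^A=2^{O(\tau)}$ ways. Every other non-terminal item is a non-root portal of weight $(5/4)^g$, for an integer $g$ with $0\le g<\log_{5/4}\tau$. The items with the same $g$ come from the same ancestor. If there are $p_g$ of them, then $\sum_gp_g(5/4)^g\le A\tau$. Their values are determined by one choice of $\lambda$ and a vector $\alpha\in\Z^{p_g}$ with $|\alpha|\le c_1\tau$. By \eqref{eq:count} with $\xi=(4/5)^g$, the number of possibilities for all these items is at most
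\[
\prod_g\tau\exp\bigl(c_1\tau(4/5)^g+2p_g(5/4)^g\bigr)\le\tau^{O(\log\tau)}\exp(5c_1\tau+2A\tau)=2^{O(\tau)} .
\]

For the second property, place the vectors of all leaves on $V$ and add them. The two copies of each portal cancel, and what remains is $b$. The triangle inequality gives the bound.

For the third property, choose the patterns from the root downwards by Lemma~\ref{lem:split}. All resulting vectors $z_x$ are admissible, so the plan is valid. The vector $z_x$ depends only on the separators at the proper ancestors of $x$, so the estimate of Lemma~\ref{lem:split} holds conditionally on them. Let $\Phi_i$ be the sum of $\|z_x\|$ over the nodes at depth $i$. Then $\Phi_0=\|b\|$ and
\[
\E[\Phi_{i+1}]\le(1+c_2/\tau)\E[\Phi_i]+c_22^iM .
\]
Iterating this inequality gives the stated bound on $\E[\Phi_q]$.
\end{proof}

It remains to discretize the edge lengths and to optimize over options and plans together.

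\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ now be the input graph. We may assume that it is simple and has $m\ge2$ vertices. Let $M$ be one plus the sum, over the vertices, of the largest absolute value of a supply in their lists. We run the following procedure for every power of two $U\ge1$ up to twice a trivial upper bound on $\max\{1,\opt\}$, and return the cheapest solution found. There are $n^{O(1)}$ such values.

Let $\widehat G$ be obtained from $G$ by reducing every length above $4U$ to $4U$, and let
\[
\eta=\frac{\eps U}{32M(m+c_22^q)},\qquad\text{where }q=\lceil\log_{5/4}m\rceil .
\]
Obtain $G'$ from $\widehat G$ by replacing each edge of length $\ell$ with a path of $\max\{1,\lceil\ell/\eta\rceil\}$ edges of length one. As $h\ge4$, the graph $G'$ is $K_h$-minor-free. It has $(n/\eps)^{O(1)}$ vertices. The supply vector $b$ of any solution is admissible, and
\begin{equation}\label{eq:scale}
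\|b\|_{\widehat G}\le\eta\|b\|_{G'}\le\|b\|_{\widehat G}+\eta mM .
\end{equation}
We construct the decomposition in $G'$, with the vertices of $G$ as terminals and with
\[
\tau=\lceil32c_2q/\eps\rceil+1+\lceil\log(2KM|V(G')|)\rceil=O(\eps^{-1}\log n).
\]

Next we find a solution and a plan valid for its supplies that minimize the total price plus $\eta$ times the cost of the plan. We first list the states of all nodes from the root downwards. A state of a child is determined by a state of its parent and a pattern at the parent. Then, for each node $x$, state $\zeta$, and $\kappa\in\{0,\dots,k\}$, we compute a value $F_x(\zeta,\kappa)$.

At a leaf $x$, we try all options for its at most $A$ terminals. We keep the choices that use at most $\kappa$ units of budget and, together with $\zeta$, give a vector $z_x$ of sum zero. The value $F_x(\zeta,\kappa)$ is the minimum of their total price plus $\eta\|z_x\|_{G'}$, or $\infty$ if there is no such choice. At an inner node $x$ with children $x_1$ and $x_2$, we set
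\[
F_x(\zeta,\kappa)=\min_{y}\ \min_{\kappa_1+\kappa_2=\kappa}\bigl(F_{x_1}(\zeta_1,\kappa_1)+F_{x_2}(\zeta_2,\kappa_2)\bigr),
\]
where $y$ ranges over the patterns at $x$, and $\zeta_1,\zeta_2$ are the states determined by $\zeta$ and $y$. Once these states and the two budgets are fixed, the choices in the two subtrees are independent. Hence the value $F$ at the root, for the empty state and budget $k$, is the desired minimum. We recover a minimizer by backtracking.

By Lemma~\ref{lem:dec}, the value $F$ is finite and the recovered options form a solution. The expected running time is $2^q\,2^{O(\tau)}(n/\eps)^{O(1)}=n^{O(1/\eps)}$.

Consider the run in which $U$ is the least power of two with $U\ge\max\{1,\opt\}$. Let $b^*$ be the supply vector of an optimal solution, and let $C$ be $\eta$ times the minimum cost of a plan valid for $b^*$. By Lemma~\ref{lem:dec} and \eqref{eq:scale}, we always have $C\ge\|b^*\|_{\widehat G}$. Since $e^{c_2q/\tau}\le1+\eps/16$ and $\|b^*\|_{\widehat G}\le U$, we also have
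\[
\E[C]\le(1+\eps/16)\bigl(\|b^*\|_{\widehat G}+\eps U/32\bigr)\le\|b^*\|_{\widehat G}+\eps U/8 .
\]
By Markov's inequality, with probability at least $1/2$ we have $C\le\|b^*\|_{\widehat G}+\eps U/4$, and therefore $F\le\opt+\eps U/4<4U$.

Assume that this holds, and let $b$ be the supply vector of the recovered solution. By Lemma~\ref{lem:dec} and \eqref{eq:scale}, its total price plus $\|b\|_{\widehat G}$ is at most $F$. In particular, an optimal transport of $b$ in $\widehat G$ uses no edge whose length was reduced. Thus $\|b\|_G=\|b\|_{\widehat G}$, and the solution costs at most $\opt+\eps U/4$. If $\opt\ge1$, then $U\le2\opt$ and this is at most $(1+\eps)\opt$. If $\opt=0$, then $U=1$ and the cost is a non-negative integer less than one, so it is zero.
\end{proof}

\section{Conclusions}

The decomposition of Section~\ref{sec:scheme} preserves every fixed admissible supply vector exactly and changes only the way in which it is transported. For this reason Theorem~\ref{thm:main} needs no assumption on the capacities, lower bounds, or prices. The excluded minor is used in three places: the padded partitions of Proposition~\ref{prop:padded}, the rounding in Lemma~\ref{lem:round}, and the intersection bound in Lemma~\ref{lem:cross}.

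Several questions remain. Our scheme is randomized, and the exponent of its running time depends on $\eps$. We do not know whether either feature can be removed. Supplies are encoded in unary, which covers explicitly listed clients but not splittable demands given in binary. Finally, the rounding in Lemma~\ref{lem:split} relies on the transport cost being linear in the distances. It would be interesting to know whether capacitated $k$-means has a polynomial-time approximation scheme on minor-free graphs that respects all constraints.

\begin{thebibliography}{99}\small

\bibitem{AGGNT} I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar. Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs. \emph{SIAM J. Comput.}, 48(3), 2019.

\bibitem{ABMMW} M.~Adamczyk, J.~Byrka, J.~Marcinkowski, S.~M. Meesum, and M.~W{\l}odarczyk. Constant-factor FPT approximation for capacitated $k$-median. In \emph{ESA}, 2019.

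\bibitem{AHK} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 8, 2012.

\bibitem{ARR} S.~Arora, P.~Raghavan, and S.~Rao. Approximation schemes for Euclidean $k$-medians and related problems. In \emph{STOC}, 1998.

\bibitem{BGG} M.~Bansal, N.~Garg, and N.~Gupta. A 5-approximation for capacitated facility location. In \emph{ESA}, 2012.

\bibitem{BLR} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM}, 57(3), 2010.

\bibitem{CG} D.~E. Carroll and A.~Goel. Lower bounds for embedding into distributions over excluded minor graph families. In \emph{ESA}, 2004.

\bibitem{CCCLPP} H.-C. Chang, V.~Cohen-Addad, J.~Conroy, H.~Le, Ma.~Pilipczuk, and Mi.~Pilipczuk. Embedding planar graphs into graphs of treewidth $O(\log^3n)$. In \emph{SODA}, 2025. arXiv:2411.00216.

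\bibitem{CA} V.~Cohen-Addad. Approximation schemes for capacitated clustering in doubling metrics. In \emph{SODA}, 2020. arXiv:1812.07721.

\bibitem{CKM} V.~Cohen-Addad, P.~N. Klein, and C.~Mathieu. Local search yields approximation schemes for $k$-means and $k$-median in Euclidean and minor-free metrics. \emph{SIAM J. Comput.}, 48(2), 2019.

\bibitem{CLPP} V.~Cohen-Addad, H.~Le, Ma.~Pilipczuk, and Mi.~Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. In \emph{FOCS}, 2023. arXiv:2304.07268.

\bibitem{CPP} V.~Cohen-Addad, Ma.~Pilipczuk, and Mi.~Pilipczuk. A polynomial-time approximation scheme for facility location on planar graphs. In \emph{FOCS}, 2019.

\bibitem{DaiLi} H.~Dai and S.~Li. Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348, 2026.

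\bibitem{DRSW} J.~Davies, P.~Rz\k{a}\.{z}ewski, J.~Spalding-Jamieson, and B.~Walczak. Revisiting separators in string graphs, region intersection graphs, and induced-minor-free graphs. arXiv:2610.23792, 2026.

\bibitem{DemirciLi} G.~Demirci and S.~Li. Constant approximation for capacitated $k$-median with $(1+\epsilon)$-capacity violation. In \emph{ICALP}, 2016.

\bibitem{EGKRTT} M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke, I.~Talgam-Cohen, and K.~Talwar. Vertex sparsifiers: new results from old techniques. \emph{SIAM J. Comput.}, 43(4), 2014.

\bibitem{FGMRS} Z.~Friggstad, F.~Grandoni, R.~Mousavi, K.~Ren, and M.~R. Salavatipour. A PTAS for Euclidean capacitated vehicle routing. arXiv:2611.19018, 2026.

\bibitem{KPR} P.~N. Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.

\bibitem{Le} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

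\bibitem{Lee} J.~R. Lee. Separators in region intersection graphs. In \emph{ITCS}, 2017. arXiv:1608.01612.

\bibitem{MP} M.~Mahdian and M.~P\'al. Universal facility location. In \emph{ESA}, 2003.

\bibitem{Matousek} J.~Matou\v{s}ek. Near-optimal separators in string graphs. \emph{Combin. Probab. Comput.}, 23(1), 2014.

\bibitem{PTW} M.~P\'al, \'E.~Tardos, and T.~Wexler. Facility location with nonuniform hard capacities. In \emph{FOCS}, 2001.

\bibitem{Sitters} R.~Sitters. An $n^{O(\log\log n)}$ time approximation scheme for capacitated VRP in the Euclidean plane. arXiv:2507.15549, 2025.

\bibitem{Svitkina} Z.~Svitkina. Lower-bounded facility location. \emph{ACM Trans. Algorithms}, 6(4), 2010.

\end{thebibliography}

\end{document}
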